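\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Sharp estimates and loss of continuity]
{Sharp estimates and loss of continuity in Monge's mass transfer problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_\ve$ be the optimal mapping for the cost $\sqrt{\ve^2+|x-y|^2}$.
Li, Santambrogio and Wang bounded the eigenvalues of $DT_\ve$ locally and
uniformly in $\ve$ for $C^{1,1}$ densities. We prove this bound for Dini
continuous densities, and show that the Dini condition cannot be weakened.
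The bound implies $|DT_\ve|\le C/\ve$, and we show that this rate is attained
by a fixed pair of smooth densities. We also answer their continuity question
in the negative: every bounded convex domain in $\R^n$, $n\ge2$, carries smooth
positive densities for which no optimal mapping of Monge's problem is
continuous and the transport density has a jump.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega,\Omega^*$ be bounded domains in $\R^n$, $n\ge2$, carrying densities
$f,g$ of equal total mass. Monge's problem is to solve
\begin{equation}\label{monge}
\min\Big\{\int_\Omega|x-T(x)|f(x)\,dx\ :\ T_\#f=g\Big\}.
\end{equation}
Minimizers exist \cite{EG,CFM,TW,Am}. There are usually many, but exactly one is
monotone along the transfer rays \cite{FM}, and we call it $T_0$. All minimizers
$T$ produce the same transport density $\sigma$ \cite{FM,Am}, defined by
\[
\int\varphi\,d\sigma=\int_\Omega\int_0^1
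\varphi\big((1-s)x+sT(x)\big)\,|x-T(x)|\,f(x)\,ds\,dx .
\]

The regularity theory of Ma, Trudinger and Wang \cite{MTW}, developed further in
\cite{Loe,Liu,LTW}, does not cover the distance cost. It does cover the costs
$c_\ve(x-y)$, where
\[
c_\ve(z)=\sqrt{\ve^2+|z|^2},\qquad 0<\ve\le1,
\]
but its constants depend on $\ve$. Li, Santambrogio and Wang \cite{LSW} studied
the corresponding optimal mappings $T_\ve$ as $\ve\to0$. Their main theorem says
that, for positive $C^{1,1}$ densities, the eigenvalues of $DT_\ve$ are locally
bounded independently of $\ve$. They also found smooth densities for which $T_0$
is not Lipschitz, so that the full matrices $DT_\ve$ are not uniformly bounded.
In that example $T_0$ is continuous, and they asked whether this is always so
for smooth positive densities on a convex domain.

Continuity is known in the plane under geometric hypotheses. Fragal\`a, Gelli and
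Pratelli \cite{FGP} treated disjoint convex supports. Li, Santambrogio and Wang
\cite{LSW2} treated nested supports when one of the sets $\{f>g\}$, $\{f<g\}$ is
convex (we follow the account of their result in \cite{Dw}). On the negative side,
Colombo and Indrei \cite{CI} extended the example of \cite{LSW} to a scale of
obstructions for $T_0$, and Dweik \cite{Dw} did the same for $\sigma$. For
$C^\infty$ densities these examples exclude H\"older exponents above $2/3$ in the
interior and above $1/2$ at the boundary. They do not exclude continuity.

This paper sharpens both results of \cite{LSW}. First, the eigenvalue bound holds
for Dini continuous densities, and in particular for H\"older continuous ones
(Theorem \ref{main}). It fails for every concave modulus of continuity that is not
Dini (Theorem \ref{nondini}). The proof in \cite{LSW} differentiates the densities
twice. We use instead a Lorentz transformation of the graph of the potential, which
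reduces the estimate to the case $\ve=1$ near a point where the gradient vanishes.
There we can use an argument of Loeper \cite{Loe} and the interior estimate of Liu,
Trudinger and Wang \cite{LTW}. The Lorentzian meaning of such costs is not new: we
recall it as a remark of Trudinger, and it underlies Brenier's relativistic cost
\cite{Br}. Our point is that the symmetry removes the parameter $\ve$.

Second, the continuity question has a negative answer in every dimension $n\ge2$.
On any bounded convex domain we take $g=1$ and find a smooth $f$, as close to $1$
as we like, for which $T_0$ and $\sigma$ have interior jumps. No other minimizer of
\eqref{monge} is continuous either (Theorem \ref{jump}). In the planar example the
Lipschitz constant of $T_\ve$ on a fixed compact set is of exact order $1/\ve$, the
largest order that the eigenvalue bound allows (Theorem \ref{rate}).

The uniform estimate is stated in Section 2 and proved in Section 3. Section 4
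contains the discontinuous example, and Section 5 determines its blow-up rate.
The necessity of the Dini condition is shown in Section 6. Section 7 lists some
questions that remain.

\section{Uniform a priori estimates}

Our potentials increase in the direction of transport, so their sign is opposite
to that in \cite{LSW}. For $u\in C^2(\Omega)$ with $|Du|<1$ put
\begin{equation}\label{defT}
L=\frac{\ve}{\sqrt{1-|Du|^2}},\qquad T(x)=x+L\,Du .
\end{equation}
Then $L(x)=c_\ve(x-T(x))$, and $T(x)$ is the only $y$ for which $x$ is a critical
point of $u+c_\ve(\cdot-y)$. We call $u$ \emph{$c_\ve$-convex} if
\begin{equation}\label{cconv}
u(x)+c_\ve(x-T(x_0))\ge u(x_0)+c_\ve(x_0-T(x_0))
\qquad\text{for all }x,x_0\in\Omega .
\end{equation}
In that case $T$ is optimal between any density and its image. Set
\[
A=\frac1L\,(I-Du\otimes Du),\qquad w=A+D^2u .
\]
Condition \eqref{cconv} gives $w\ge0$, and differentiating \eqref{defT} gives
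$DT=A^{-1}w$. The equation for the potential is
\begin{equation}\label{pde}
\det DT=\frac{f}{g\circ T}\quad\text{in }\Omega,\qquad T(\Omega)\subset\Omega^*.
\end{equation}

A \emph{modulus} is a continuous nondecreasing function $\omega$ on $[0,\infty)$
with $\omega(0)=0$. It is \emph{Dini} if $\int_0^1\omega(s)\,ds/s<\infty$.
A function $f$ has modulus $\omega$ if $|f(x)-f(x')|\le\omega(|x-x'|)$ for all
$x,x'$ in its domain.

\begin{theorem}\label{main}
Let $\Omega,\Omega^*\subset B_R$ be domains in $\R^n$. Let $f,g$ take values in
$[\Lambda^{-1},\Lambda]$ and have a Dini modulus $\omega$. If $u\in C^2(\Omega)$ is
a $c_\ve$-convex solution of \eqref{pde}, then at every point $x$ with
$\dist(x,\partial\Omega)\ge\rho>0$ the eigenvalues of $DT$ lie in $[C^{-1},C]$.
Equivalently,
\begin{equation}\label{est}
C^{-1}A\le w\le CA .
\end{equation}
The constant $C$ depends only on $n,R,\Lambda,\omega,\rho$, and not on
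$\ve\in(0,1]$.
\end{theorem}

In particular the trace of $DT$, which is the quantity $W$ of
\cite[Theorem 1]{LSW}, is bounded. The eigenvalues of $A$ are $1/L$ and
$\ve^2/L^3$. Writing $DT=A^{-1/2}(A^{-1/2}wA^{-1/2})A^{1/2}$, we get a bound for
the whole matrix.

\begin{corollary}\label{lip}
At the same points, $|DT|\le CL/\ve\le C(1+2R)/\ve$.
\end{corollary}

Suppose that $\Omega\subset\Omega^*$ and that $\Omega^*$ is convex. As noted in
\cite{LSW}, the domains then satisfy the convexity condition of \cite{MTW} for every
$\ve$. For densities with positive upper and lower bounds, the potential of $T_\ve$
is therefore smooth in $\Omega$ if $f,g$ are smooth \cite{MTW,TW2}, and $C^2$ if they
are Dini continuous \cite{LTW}. So in this setting Theorem \ref{main} and
Corollary \ref{lip} apply to $T_\ve$ with no a priori assumption on the potential.

\section{Proof of Theorem \ref{main}}

The cost $c_1$ satisfies the conditions (A1)--(A3) of \cite{MTW}. We use the
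interior estimate of \cite{LTW} for this one cost, in the following form. See also
\cite[Theorem 2]{Ra}.

\begin{thmA}[Liu, Trudinger and Wang]
Let $\ve=1$, and let $u\in C^2(B_r)$ be $c_1$-convex with $|Du|\le1/2$. Suppose that
$\det w$ takes values in $[\Lambda^{-1},\Lambda]$ and has a Dini modulus $\omega$.
Then $|D^2u(0)|\le C(n,r,\Lambda,\omega)$.
\end{thmA}

The hypothesis $|Du|\le1/2$ typically fails when $\ve$ is small. The next two lemmas
restore it. Place the point under consideration at the origin, and assume that
$u(0)=0$ and $Du(0)=\beta e_1$ with $0\le\beta<1$. Put $L_0=L(0)\le1+2R$ and
$\gamma=(1-\beta^2)^{-1/2}=L_0/\ve$. On $\R^n\times\R$, with the quadratic form
$|z|^2-s^2$, consider the Lorentz transformation
\[
\mathcal B(z,s)=\big(\gamma(z_1+\beta s),\,z_2,\dots,z_n,\,\gamma(\beta z_1+s)\big).
\]
Let $\pi(z,s)=z$. Although $\mathcal B$ may be large,
\begin{equation}\label{boostnorm}
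|\ve\pi\mathcal B(z,s)|\le L_0(|z|+|s|).
\end{equation}

\begin{lemma}\label{boost}
Let $r=\min\{1,\rho/(2+4R)\}$. There is a $c_1$-convex function
$\tilde u\in C^2(B_r)$, with $\tilde u(0)=0$ and $D\tilde u(0)=0$, whose graph is
mapped by $\ve\mathcal B$ into the graph of $u$. Let $\tilde T$ be its mapping
\eqref{defT} for $\ve=1$, and let
$\tilde N=(D\tilde u,1)/\sqrt{1-|D\tilde u|^2}$. For $z\in B_r$ and
$x=\ve\pi\mathcal B(z,\tilde u(z))$ we have
\begin{equation}\label{Tboost}
T(x)=\ve\pi\mathcal B\big((z,\tilde u(z))+\tilde N(z)\big),
\end{equation}
and the matrices $DT(x)$ and $D\tilde T(z)$ are similar.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the graph of $u$ over $B_\rho$. It is spacelike, with future unit
normal $N=(Du,1)/\sqrt{1-|Du|^2}$. For $X=(x,u(x))$,
\begin{equation}\label{parallel}
X+\ve N=(T(x),\,u(x)+L(x)).
\end{equation}
Let $\mathcal H=\{(z,s):s>\sqrt{1+|z|^2}\}$. By \eqref{parallel}, condition
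\eqref{cconv} on $B_\rho$ says exactly that
\begin{equation}\label{inv}
X_0+\ve N(X_0)-X\notin\ve\mathcal H\qquad\text{for all }X,X_0\in\Sigma .
\end{equation}
Since $N$ has constant length, $dN$ maps each tangent space of $\Sigma$ to itself.
Differentiating \eqref{parallel} gives $\pi\circ(I+\ve\,dN)=DT\circ\pi$ on that
space. Thus $DT$ is similar to $I+\ve\,dN$.

The surface $\tilde\Sigma=(\ve\mathcal B)^{-1}\Sigma$ consists of the points $(z,s)$
with
\[
\ve z=\big(\gamma(x_1-\beta u(x)),x_2,\dots,x_n\big),\qquad
\ve s=\gamma(u(x)-\beta x_1).
\]
As $1-\beta D_1u>0$, the map $x\mapsto z$ is a $C^2$ diffeomorphism of $B_\rho$ onto
an open set $U$. So $\tilde\Sigma$ is the graph of a function $\tilde u\in C^2(U)$,
and it is spacelike. The inequality $|u(x)|\le|x|$ is Lorentz invariant, hence
$|s|\le|z|$. Then $|x|\le2L_0|z|$ by \eqref{boostnorm}. It follows that $U\cap B_r$ is
relatively closed in $B_r$, and therefore $B_r\subset U$.

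Finally, $\mathcal B\tilde N=N$ at corresponding points, and
$\mathcal B\mathcal H=\mathcal H$. Hence $\tilde\Sigma$ satisfies \eqref{inv} with
$\ve=1$, formula \eqref{Tboost} holds, and $\mathcal B$ conjugates $I+d\tilde N$ to
$I+\ve\,dN$. Since $N(0)=\mathcal B(0,1)$, we have $D\tilde u(0)=0$.
\end{proof}

The next lemma is a local form of Loeper's estimate \cite{Loe}, with a smaller
exponent. We include his argument because we must not assume that $|Du|$ stays away
from $1$.

\begin{lemma}\label{holder}
Let $\ve=1$ and $r\le1$. Let $u\in C^2(B_r)$ be $c_1$-convex, with $Du(0)=0$ and
$\det DT\le\Lambda$. There are $r'\in(0,r)$ and $C$, depending only on
$n,r,\Lambda$, such that $|Du|\le1/4$ in $B_{r'}$ and
\begin{equation}\label{hold}
|Du(x_0)-Du(x_1)|\le C|x_0-x_1|^{1/(4n)}\qquad\text{for }x_0,x_1\in B_{r'}.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove the inequality in \eqref{hold} for points $x_0,x_1\in B_{r/8}$
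with $|Du(x_i)|\le1/4$. Taking $x_0=0$, we then see that $|Du|$ cannot reach $1/4$
in a ball of controlled radius.

Let $d=|x_0-x_1|$. The functions
$u(x_i)+c_1(x_i-T(x_i))-c_1(\cdot-T(x_i))$, $i=0,1$, lie below $u$ and touch it at
$x_i$. So they agree at some point of $[x_0,x_1]$. Move that point to the origin and
subtract their common value. The two functions become $\ell_{p_0},\ell_{p_1}$, where
\[
\ell_p(x)=c_1(y_p)-c_1(x-y_p),\qquad y_p=\frac{p}{\sqrt{1-|p|^2}} .
\]
Since $|D^2c_1|\le1$, we have $|p_i-Du(x_i)|\le d$, and so $|p_i|\le1/2$. Since $u$
and $\ell_{p_0}$ are $1$-Lipschitz, $u(0)\le2d$. Put $q=p_1-p_0$ and
$\delta=|q|\le1$. We must show that $d\ge c\delta^{4n}$, and may assume $\delta>0$.

For $|p|\le3/4$ and $|x|\le1$,
\[
\ell_p(x)=p\cdot x-\tfrac12\sqrt{1-|p|^2}\,\big(|x|^2-(p\cdot x)^2\big)+O(|x|^3),
\]
and the first two $p$-derivatives of the remainder are also $O(|x|^3)$. Let
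$p_\theta=p_0+\theta q$ and $\varphi(\theta)=\ell_{p_\theta}(x)$ for
$0\le\theta\le1$. Then
\[
\varphi'=q\cdot x+O(\delta|x|^2),\qquad
\varphi''\ge\tfrac38\delta^2|x|^2-C\delta|x|\,|q\cdot x|-C\delta^2|x|^3 .
\]
Fix a small $\kappa>0$, and let $|x|\le s_0$ with $s_0\le r/2$ much smaller than
$\kappa$. If $|q\cdot x|\le\kappa\delta|x|$, then $\varphi''\ge\delta^2|x|^2/4$.
Otherwise $\varphi'$ has constant sign and $|\varphi'|\ge\kappa\delta|x|/2$. In both
cases
\[
u(x)\ge\max\{\varphi(0),\varphi(1)\}\ge\ell_{p_\theta}(x)+2\kappa_1\delta^2|x|^2
\qquad\text{for }\tfrac14\le\theta\le\tfrac34,
\]
with a fixed $\kappa_1>0$.

Let $s\le s_0$, and let $E$ be the $\kappa_2\delta^2s$-neighbourhood of
$\{p_\theta:\frac14\le\theta\le\frac34\}$, with $\kappa_2$ small. As
$|D_p\ell_p(x)|\le C|x|$, we have $u-\ell_p\ge\kappa_1\delta^2s^2$ on $\partial B_s$
for all $p\in E$. Suppose that $\kappa_1\delta^2s^2>2d$. Then $u-\ell_p$ has a minimum
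inside $B_s$, and $T=y_p$ there. The map $p\mapsto y_p$ has Jacobian at least $1$, so
\[
c\,\delta(\delta^2s)^{n-1}\le|E|\le|T(B_s)|\le\Lambda|B_s| .
\]
This is false for $s=\kappa_3\delta^{2n-1}$ with $\kappa_3\le s_0$ small. For that
$s$ we therefore have $2d\ge\kappa_1\delta^2s^2=\kappa_1\kappa_3^2\delta^{4n}$.
\end{proof}

We can now prove Theorem \ref{main}. By Lemma \ref{boost},
$\det D\tilde T(z)=f(x)/g(T(x))\le\Lambda^2$, so Lemma \ref{holder} applies to
$\tilde u$. By \eqref{boostnorm}, \eqref{Tboost} and \eqref{hold}, both $x$ and $T(x)$
are H\"older continuous functions of $z\in B_{r'}$, with exponent $1/(4n)$ and with
constants independent of $\ve$. Consequently
\[
\det\tilde w=(1-|D\tilde u|^2)^{\frac{n+2}2}\,\frac{f(x)}{g(T(x))}
\]
has uniform positive upper and lower bounds in $B_{r'}$, and has the modulus
$C\omega(Cs^{1/(4n)})+Cs^{1/(4n)}$. This modulus is Dini. Theorem A gives
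$|D^2\tilde u(0)|\le C$.

The matrix $DT(0)$ is similar to $D\tilde T(0)=I+D^2\tilde u(0)\ge0$, so its
eigenvalues lie in $[0,C]$. Their product is at least $\Lambda^{-2}$, which bounds
them from below. \qed

\section{A counterexample to continuity}

\begin{theorem}\label{jump}
Let $\Omega=\Omega^*$ be a bounded convex domain in $\R^n$, $n\ge2$, and let $g=1$.
There is a density $f$ of the same mass, with $f-1\in C_c^\infty(\Omega)$ and
$|f-1|\le1/2$, such that:
\begin{itemize}
\item[(i)] $T_0$ and $\sigma$ have a jump across an open piece of a hyperplane;
\item[(ii)] no minimizer of \eqref{monge} agrees a.e.\ with a continuous mapping, and
none belongs to $W^{1,1}_{\rm loc}(\Omega)$;
\item[(iii)] there is no sequence $\ve_k\to0$ along which $T_{\ve_k}$ is locally
equicontinuous.
\end{itemize}
Moreover $f$ can be taken arbitrarily close to $1$ in any $C^m$ norm.
\end{theorem}

As in \cite{LSW,CI,Dw}, we choose the transfer rays first. The new feature is that
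the rays break. Below a hyperplane they are long and parallel. Above it they come in
two shorter families, one diverging and one converging, separated by a gap where
$f=g$. The same smooth function $f-g$ is balanced along all three families, but mass
crosses the gap only below the hyperplane. The picture resembles the half-space
solution of an obstacle problem.

A dilation multiplies $\ve$ by a constant, so we may assume that
$[-6,6]^n\subset\Omega$. Write $x=(t,y,z)\in\R\times\R\times\R^{n-2}$, omitting $z$ if
$n=2$. Choose an odd function $h\in C_c^\infty(\R)$, with $|h|\le1/2$, which is
positive on $(-3,-2)$, negative on $(-2,-1)$, zero elsewhere on $(-\infty,0]$, and
satisfies
\begin{equation}\label{moment}
\int_{-3}^{-1}h(t)(t+4)\,dt=0 .
\end{equation}
A combination of two bump functions will do, and so will any smaller positive
multiple of it. Put
\[
J_-(t)=1,\quad J_+(t)=1-\frac{|t|}4,\quad
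H(t)=\int_{-3}^th,\quad H_+(t)=\int_{-3}^thJ_+ .
\]
Both $H$ and $H_+$ are even. By \eqref{moment}, $H_+$ is positive for $1<|t|<3$ and
zero elsewhere. On the other hand, $H$ is positive on all of $(-3,3)$, because on
$[-1,1]$ it equals
\[
F:=\int_{-3}^{-1}h=-\frac12\int_{-3}^{-1}h(t)(t+2)\,dt>0 .
\]

For $|t|<4$ define $\theta$ by $y=\theta J_\pm(t)$, where the sign is that of $y$.
In the coordinates $(t,\theta,z)$, Lebesgue measure is $J_\pm(t)\,dt\,d\theta\,dz$.
Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on
$[-\frac12,\frac12]$. Set
\begin{equation}\label{deff}
f=1+\chi(\theta)\chi(|z|)h(t)\quad\text{for }|t|<4,\qquad f=1\quad\text{elsewhere}.
\end{equation}
This function is smooth, since $\chi(\theta)=1$ near $\{y=0\}$ and $h=0$ near $t=0$.
Note that $f=1+h(t)$ whenever $|y|\le1/8$ and $|z|\le1/2$.

Define $T_0$ to be the identity outside $\{|t|<3,\ |\theta|<1,\ |z|<1\}$. Inside that
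set, let it keep $\theta,z$ fixed and send $t$ to the number $\tau$ given by
\[
\int_{-3}^\tau J_\pm=\int_{-3}^t\big(1+\chi(\theta)\chi(|z|)h\big)J_\pm .
\]
For fixed $\theta,z$, this is an increasing bijection of $(-3,3)$ with $\tau\ge t$,
and it pushes $fJ_\pm\,dt$ to $J_\pm\,dt$. Hence $(T_0)_\#f=g$. If $\theta>0$, it
fixes every $t\in[-1,1]$.

\begin{lemma}\label{potential}
There is a $1$-Lipschitz function $u_0=u_0(t,y)$ such that
$u_0(T_0(x))-u_0(x)=|T_0(x)-x|$ for all $x$. It is smooth, with $|Du_0|<1$, in the
gap $G=\{|t|<1,\ 0<y<1\}$.
\end{lemma}

\begin{proof}
Let $P_\pm=(\pm4,0)$, and put
\[
u_-=|(t,y)-P_-|-4,\qquad u_+=4-|(t,y)-P_+| .
\]
On the convex set $\{|t|\le3,\ y\le1\}$ define the continuous function
\[
u_0=\begin{cases}
t,& y\le0,\\
u_-,& y\ge0,\ t\le-1,\\
\frac{1-t}2\,u_-+\frac{1+t}2\,u_+,& y\ge0,\ |t|\le1,\\
u_+,& y\ge0,\ t\ge1.
\end{cases}
\]
In $G$ we have $Du_0=p-\delta e_1$, where $p$ is a convex combination of $Du_-$ and
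$Du_+$, and $\delta=(u_--u_+)/2$. There $|p|\le1$, $p_1\ge3/\sqrt{10}$ and
$0<\delta\le1/6$. Therefore
\[
|Du_0|^2\le1-2\delta p_1+\delta^2\le1-\delta\qquad\text{in }G.
\]
In the other three regions $|Du_0|=1$. So $u_0$ is $1$-Lipschitz, and we extend it by
composing with the nearest point projection onto its domain.

For $y\le0$, the mapping $T_0$ moves points in the direction $e_1$. For $y>0$, it
moves them in the $(t,y)$-plane, either straight away from $P_-$ within $\{t\le-1\}$
or straight towards $P_+$ within $\{t\ge1\}$. In each case $u_0$ increases at unit
rate.
\end{proof}

For any $S$ with $S_\#f=g$,
\[
\int|S(x)-x|f\ge\int(u_0\circ S-u_0)f=\int u_0(g-f),
\]
with equality for $S=T_0$. Thus $T_0$ is optimal, and every optimal $S$ satisfies
\begin{equation}\label{calib}
u_0(S(x))-u_0(x)=|S(x)-x|\qquad\text{for a.e. }x .
\end{equation}
Since $T_0$ is increasing along the transfer rays, it is the monotone optimal mapping.

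\begin{proof}[Proof of Theorem \ref{jump}]
Let $Q=\{(y,z):|y|<1/8,\ |z|<1/2\}$. In $(-1,1)\times Q$ the construction gives
\[
T_0(x)=\begin{cases}x+Fe_1,&y<0,\\ x,&y>0,\end{cases}
\qquad
\sigma(x)=\begin{cases}F,&y<0,\\ 0,&y>0.\end{cases}
\]
Indeed, on a horizontal ray the mass passing the point $t$ is
$\int_{-3}^t(f-g)=H(t)$, and no mass passes through $G$. This proves (i).

Let $S$ be any optimal mapping. By \eqref{calib}, for a.e.\ $x$ with $S(x)\ne x$, the
function $u_0$ increases at unit rate along $[x,S(x)]$. The direction of this segment
equals $Du_0$ at each of its points where $u_0$ is differentiable. So the segment does
not meet $G$. If it meets $\{y<0\}$, it is parallel to $e_1$ and lies in
$\{|t|\le3\}$. Let $\zeta(t)=\max\{-1,\min\{t,1\}\}$, let $S^1$ be the first component
of $S$, and put
\[
\Phi(y,z)=\int_{-3}^3\big[\zeta(S^1(t,y,z))-\zeta(t)\big](1+h(t))\,dt,
\qquad(y,z)\in Q .
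\]

Suppose $y>0$. A point with $-3<t<-1$ moves along a half-line from $P_-$ that enters
$G$ at $t=-1$, so $S^1\le-1$. A point with $|t|<1$ is fixed, and a point with $1<t<3$
has $S^1\ge t$. Hence $\Phi=0$ a.e.\ in $Q\cap\{y>0\}$.

Now let $\xi(y,z)$ be bounded and vanish outside $Q\cap\{y<0\}$. Then $\xi\circ S=\xi$
a.e.\ in $\Omega$, and
\[
\int_Q\xi\Phi=\int_\Omega\big[(\zeta\xi)\circ S-\zeta\xi\big]f
=\int_\Omega\zeta\xi\,(g-f)=-\int_{-3}^3\zeta h\,dt\int_Q\xi=2F\int_Q\xi .
\]
So $\Phi=2F$ a.e.\ in $Q\cap\{y<0\}$, and $\Phi$ is a nonconstant step function. If $S$
were continuous or in $W^{1,1}_{\rm loc}$, the same would be true of $\Phi$. This
proves (ii).

Since $|z|\le c_\ve(z)\le|z|+\ve$, a locally uniform limit of mappings $T_{\ve_k}$ with
$\ve_k\to0$ would be a continuous minimizer of \eqref{monge}. So (iii) follows from
(ii) and the Arzel\`a--Ascoli theorem. For the last assertion, replace $h$ by a small
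multiple.
\end{proof}

\section{The exact blow-up rate}

We now show that Corollary \ref{lip} is sharp for densities that do not depend on
$\ve$.

\begin{theorem}\label{rate}
Let $\Omega=\Omega^*$ be a bounded convex planar domain containing $K=[-6,6]^2$. Let
$g=1$, and let $f$ be given by \eqref{deff}. There is $C$ such that, for all small
$\ve$,
\[
\frac1{C\ve}\le\sup_K|DT_\ve|\le\frac C\ve .
\]
\end{theorem}

The same rate occurs for $n\ge3$ on $\Omega\times(0,1)^{n-2}$, with densities
independent of $z$. Projection onto the first two variables does not increase the
cost, so the optimal mapping there is $T_\ve\times\mathrm{id}$.

The upper bound is Corollary \ref{lip}. Suppose that the lower bound fails, so that
\begin{equation}\label{hyp}
\ve_k\to0,\qquad \ve_k\sup_K|DT_{\ve_k}|\to0
\end{equation}
along some sequence. We will see that, in tubes of width $\ve_k$, the mappings then
behave like one-dimensional transports with an affine weight $J$. We then produce a
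tube whose weight violates the mass balance. Throughout the section we pass to
subsequences freely.

Let $u_k$ be the smooth potentials, with $u_k(0)=0$. They converge uniformly to a
$1$-Lipschitz function $\bar u$. Taking $x=T_{\ve_k}(x_0)$ in \eqref{cconv} gives
\[
u_k(T_{\ve_k}(x_0))-u_k(x_0)\ge|T_{\ve_k}(x_0)-x_0|-\ve_k .
\]
Hence $\int\bar u\,(g-f)$ is at least the minimum in \eqref{monge}, and so
$\bar u(T_0(x))-\bar u(x)=|T_0(x)-x|$ a.e. Thus $D\bar u=Du_0$ at almost every point
moved by $T_0$. By connectedness,
\begin{equation}\label{limit}
\bar u=u_0\quad\text{on }\big([-3,3]\times[-\tfrac18,\tfrac18]\big)\setminus G .
\end{equation}

Consider points $x_k\to(t_0,0)$, with $|t_0|<3$, and orthonormal frames
$(\nu_k,\xi_k)\to(e_1,e_2)$. For $|t|\le5$ and $\eta$ in a bounded set, define
\begin{gather*}
X_k(t,\eta)=x_k+(t-t_0)\nu_k+\ve_k\eta\,\xi_k,\\
\psi_k=\frac{u_k\circ X_k-u_k(x_k)-(t-t_0)}{\ve_k^2},\qquad
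q_k=-\partial_t\psi_k,\qquad m_k=q_k^{-1/2}.
\end{gather*}
For large $k$ the points $X_k$ lie in $K$. We drop the index where convenient, and
evaluate $L$, $A$ and the derivatives of $u$ at $X_k$. We have
\begin{equation}\label{q}
2q=\frac{2(1-Du\cdot\nu)}{\ve^2}=\frac1{L^2}+\frac{|Du-\nu|^2}{\ve^2}.
\end{equation}
In particular $0<m_k\le\sqrt2L\le C$ and $\psi_\eta^2\le2q$. Moreover
\[
\psi_{tt}=u_{\nu\nu}/\ve^2,\qquad\psi_{t\eta}=u_{\nu\xi}/\ve,\qquad
\psi_{\eta\eta}=u_{\xi\xi}.
\]
By \eqref{est}, $-A\le D^2u\le CA$. Since $A(\nu,\nu)\le2\ve^2q/L$ and
$A(\xi,\xi)\le1/L\le\sqrt{2q}$, this gives
\begin{equation}\label{second}
|\psi_{tt}|\le Cq^{3/2},\qquad|\psi_{t\eta}|\le Cq,\qquad
-1\le L\psi_{\eta\eta}\le C .
\end{equation}
The first two inequalities say that
\begin{equation}\label{m}
|\partial_tm_k|\le C,\qquad|\partial_\eta m_k|\le Cm_k .
\end{equation}
So we may assume that $m_k\to m$ locally uniformly on $[-5,5]\times\R$.

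\begin{lemma}\label{tube}
Suppose that $q_k(t_0,0)$ is bounded. Let $(a,b)$ be the component of
$\{t\in(-5,5):m(t,0)>0\}$ containing $t_0$. Then $-3\le a<b\le3$, and there is an
affine function $J$, positive on $(a,b)$ and with $J(t_0)=1$, such that
\begin{equation}\label{balance}
\int_a^thJ>0\quad\text{for }a<t<b,\qquad\int_a^bhJ=0 .
\end{equation}
Along a subsequence, $\partial_{yy}u_k(x_k)\to J'$.
\end{lemma}

\begin{proof}
By \eqref{m}, $q_k$ is bounded on compact subsets of $(a,b)\times\R$. On such sets $L$
has positive upper and lower bounds, and $\psi_k$ is bounded in $C^2$ by
\eqref{second}. We have $L^{-2}=-2\psi_t-\psi_\eta^2-\ve^2\psi_t^2$, and \eqref{pde}
becomes
\[
\det(D^2\psi+\hat A)=\frac{f\circ X_k}{L^4},\qquad
\hat A=\frac1L\begin{pmatrix}
L^{-2}+\psi_\eta^2&-(1+\ve^2\psi_t)\psi_\eta\\
-(1+\ve^2\psi_t)\psi_\eta&1-\ve^2\psi_\eta^2\end{pmatrix}.
\]
The matrix $D^2\psi+\hat A$ is positive and bounded, and its determinant is bounded
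below. So the equation is uniformly elliptic, with data that are smooth in
$(t,\eta,D\psi)$ uniformly in $k$. The Evans--Krylov estimate
\cite[Theorem 17.14]{GT} bounds $\psi_k$ in $C^{2,\alpha}_{\rm loc}$. Hence we may
assume that $\psi_k\to\psi$ in $C^2_{\rm loc}$ and $L\circ X_k\to d>0$ in
$C^1_{\rm loc}$.

Since $|DL|\le1+|DT|$, hypothesis \eqref{hyp} shows that $d$ depends on $t$ alone. In
the coordinates $(t,\eta)$ the mapping $T_{\ve_k}$ is
$(t+L(1+\ve^2\psi_t),\ \eta+L\psi_\eta)$, and its Jacobian determinant is
$f\circ X_k$. In the limit,
\[
2\psi_t+\psi_\eta^2=-d^{-2},\qquad(1+d')(1+d\psi_{\eta\eta})=1+h .
\]
By the second equation, $\psi_\eta=\kappa(t)\eta+\beta(t)$. The first then gives
$\kappa'+\kappa^2=0$ and $\beta'+\kappa\beta=0$. So $J=\exp\int_{t_0}^t\kappa$ is
affine, $\kappa=J'/J$ and $\beta=\beta(t_0)/J$. As $u_{\nu\nu}$ and $u_{\nu\xi}$ tend
to $0$ at $x_k$, we get $\partial_{yy}u_k(x_k)\to\kappa(t_0)=J'$. By \eqref{second},
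$-1\le d\kappa\le C$. Therefore $M=dJ+\frac12J'd^2$ satisfies
\[
M\ge\tfrac12dJ>0,\qquad M'=J\big[(1+d')(1+d\kappa)-1\big]=hJ\qquad\text{on }(a,b).
\]

It remains to examine the endpoints. The bounds on $\psi_k$ and \eqref{limit} give
$\bar u(t,0)=t$ on $(a,b)$. Suppose that $a<-4$. Take $x'=(a',0)$ with $a<a'<-4$, and
$x=(-2,\frac18)$. By \eqref{limit},
\[
\bar u(x)-\bar u(x')=|x-P_-|+|P_--x'|>|x-x'|,
\]
which is impossible. So $a\ge-4$, and in the same way $b\le4$. Consequently $m(t,0)$
vanishes at $a$ and $b$, that is, $d^{-2}+\beta(t_0)^2J^{-2}\to\infty$ there.

At an endpoint where $J\ne0$, this forces $d\to0$. At an endpoint where $J=0$, we have
$J'\ne0$ and $d\le CJ/|J'|\to0$. Thus $M\to0$ at both ends, which proves
\eqref{balance}. Since $h=0$ outside $[-3,3]$, \eqref{balance} implies $a\ge-3$ and
$b\le3$.
\end{proof}

Next we show that the tubes are long enough. Let $s\in\{-2,2\}$, so that $h>0$ on
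$(s-1,s)$ and $h<0$ on $(s,s+1)$. Put $\phi_k(y)=u_k(s,y)$ on
$I=[-\frac18,\frac18]$. An interior point $y$ of $I$ is an \emph{upper} or
\emph{lower contact point} if, with the upper or lower sign respectively,
\begin{equation}\label{contact}
\pm\big[\phi_k(y')-\phi_k(y)-\phi_k'(y)(y'-y)\big]\le\tfrac38(y'-y)^2
\qquad\text{for all }y'\in I .
\end{equation}
By \eqref{limit}, $\phi_k$ converges uniformly to $\phi=u_0(s,\cdot)$. This function
is $C^{1,1}$, with $\phi'(0)=0$ and $|\phi''|\le1/2$.

\begin{lemma}\label{barrier}
Let $y_k\to0$ be upper (respectively lower) contact points. Put $x_k=(s,y_k)$,
$\beta_k=\phi_k'(y_k)$ and $\nu_k=(\sqrt{1-\beta_k^2},\beta_k)$. Then $\nu_k\to e_1$,
and $q_k(\cdot,0)$ is uniformly bounded on compact subsets of $(s-1,s]$ (respectively
$[s,s+1)$).
\end{lemma}

\begin{proof}
Upper signs refer to upper contact points. Passing to the limit in \eqref{contact}
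shows that $\beta_k\to\phi'(0)=0$. Fix $\rho\in(\frac12,1)$ and $r_*\in(0,\frac14)$.
Put
\[
O_k=x_k\mp\rho\nu_k\to O=(s\mp\rho,0),\qquad r=|x-O_k| .
\]
For a small $\lambda>0$ let
\[
\delta(r)=\lambda re^{-16r^2},\qquad
\Gamma_k(r)=\int_0^r\frac{\delta}{\sqrt{\ve_k^2+\delta^2}} .
\]
Then $\Gamma_k(r)\to r$ uniformly on $[0,2]$, and the oscillation of $r-\Gamma_k(r)$ on
$[r_*,2]$ is $O(\ve_k^2)$.

The function $v_k(x)=\pm\Gamma_k(r)$ is smooth. Its mapping \eqref{defT} is the radial
map $S_k:r\mapsto r\pm\delta(r)$. For small $\lambda$ the eigenvalues of $DS_k$ are
positive, and
\[
\pm(\det DS_k-1)=\lambda e^{-16r^2}\big(2-32r^2+O(\lambda)\big)
\qquad\text{for }r\le2 .
\]
This is negative for $r\ge1/3$, and it is $O(\lambda)$ for $r\le1/3$. On the segment
$[O,(s,0)]$ we have $\pm h\ge0$, with a positive lower bound within distance $1/3$ of
$O$. We can therefore fix $\lambda$ so that, for large $k$,
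\begin{equation}\label{strict}
\pm(f-\det DS_k)>0\quad\text{in a fixed neighbourhood of }[O,(s,0)].
\end{equation}

Let $\mathcal R$ be the closed rectangle where $y\in I$ and $t$ lies between $s\mp1$
and $s$. Let $\hat x_k$ maximize $\pm(u_k-v_k)$ on $\mathcal R$. These functions
converge uniformly to $\pm u_0-|x-O|$. Since $u_0$ is $1$-Lipschitz and
$Du_0(O)=e_1$, the limit is maximal exactly on $[O,(s,0)]$. So $\hat x_k$ approaches
this segment.

If $\hat x_k$ were interior to $\mathcal R$, then $u_k$ and $v_k$ would have the same
gradient there, hence the same matrix $A$, and $\pm D^2(u_k-v_k)\le0$. Both
$A+D^2u_k$ and $A+D^2v_k$ are positive, so we would get $\pm(f-\det DS_k)\le0$,
contrary to \eqref{strict}. Thus $\hat x_k$ lies on the side $\{t=s\}$ for large $k$.

On that side, $r$ is a function of $y$ with $r(y_k)=\rho$ and $r'(y_k)=\pm\beta_k$.
Also, uniformly on $I$,
\[
r''\to\rho^{-1}(1+y^2/\rho^2)^{-3/2}\ge(17/16)^{-3/2}>3/4 .
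\]
So \eqref{contact} gives $\pm u_k-r\le\pm u_k(x_k)-\rho$ on $\{s\}\times I$. Let
$l=\rho-r_*$, and compare the values of $\pm(u_k-v_k)$ at $x_k\mp l\nu_k$ and at
$\hat x_k$. We obtain
\[
\pm u_k(x_k\mp l\nu_k)-r_*\le\pm u_k(x_k)-\rho+C\ve_k^2 .
\]
This says that the integral of $q_k(\cdot,0)=m_k(\cdot,0)^{-2}$ over the interval
between $s\mp l$ and $s$ is at most $C$. By \eqref{m}, $m_k$ is uniformly Lipschitz in
$t$, so it has a uniform positive lower bound on this closed interval. Finally, $l$
can be taken arbitrarily close to $1$.
\end{proof}

\begin{lemma}\label{allcontact}
There is $r_1>0$ such that, for $s=\pm2$ and all large $k$, every point of
$[-r_1,r_1]$ is both an upper and a lower contact point.
\end{lemma}

\begin{proof}
Let $s=-2$, and let $y_k\to0$ be contact points of one kind. By Lemma \ref{barrier},
Lemma \ref{tube} applies. For upper contact points $a=-3$, so
\[
0=\int_{-3}^bhJ=H(b)J(b)-J'\int_{-3}^bH ,
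\]
and $J'\ge0$. For lower contact points $b\ge-1$, and $-3\le a<-2$. Writing
$J=\frac12(t+4)+(J'-\frac12)(t+2)$, we get from \eqref{balance}
\[
0\le\int_a^{-1}hJ=\frac12\int_a^{-1}h(t)(t+4)\,dt
+\Big(J'-\frac12\Big)\int_a^{-1}h(t)(t+2)\,dt .
\]
The first integral on the right is nonpositive by \eqref{moment}, and the second is
negative. So $J'\le1/2$.

Since $h$ is odd, \eqref{balance} is invariant under
$(a,b,J(t))\mapsto(-b,-a,J(-t))$. For $s=2$ we thus get $J'\le0$ at lower contact
points and $J'\ge-1/2$ at upper ones. These conclusions hold for every subsequence and
every choice of $y_k\to0$. Hence there is $r_1\in(0,\frac1{16})$ such that, for
$s=\pm2$, large $k$ and $|y|\le2r_1$,
\begin{equation}\label{curv}
\phi_k''\ge-\tfrac58\ \text{ at upper contact points},\qquad
\phi_k''\le\tfrac58\ \text{ at lower contact points}.
\end{equation}

Let $\conv$ denote the convex envelope on $I$, and put
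\[
\phi_k^+=\tfrac38y^2-\conv(\tfrac38y^2-\phi_k),\qquad
\phi_k^-=\conv(\tfrac38y^2+\phi_k)-\tfrac38y^2 .
\]
These functions are $C^{1,1}$ inside $I$, and $\phi_k^-\le\phi_k\le\phi_k^+$. The upper
and lower contact sets are $\{\phi_k^+=\phi_k\}$ and $\{\phi_k^-=\phi_k\}$. We have
$(\phi_k^\pm)''=\phi_k''$ a.e.\ on the corresponding contact set, and
$(\phi_k^\pm)''=\pm3/4$ off it. Let $D_k=\phi_k^+-\phi_k^-$. As $|\phi''|\le1/2$, we
have $D_k\to0$ uniformly. By \eqref{curv},
\[
D_k''\ge\tfrac18\qquad\text{a.e.\ on }\{D_k>0\}\cap(-2r_1,2r_1).
\]

We finish with the nondegeneracy argument for the obstacle problem \cite{Ca}. Suppose
that $D_k(y_0)>0$ with $|y_0|\le r_1$. The function $D_k-(y-y_0)^2/16$ is convex on the
component of the above set that contains $y_0$, so it is positive at an endpoint of
that component. This endpoint must be $\pm2r_1$. Then $\max D_k\ge r_1^2/16$, which is
false for large $k$.
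\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Take $s=-2$. Then $\phi''=0$ for $y<0$, and $\phi''(y)\to1/2$ as $y\downarrow0$. The
smooth functions $\phi_k$ converge uniformly to $\phi$. Using second differences and
the intermediate value theorem, we find $y_k\to0$ with $\phi_k''(y_k)=1/4$.

By Lemma \ref{allcontact}, these are contact points of both kinds. Lemmas
\ref{barrier} and \ref{tube} give
\[
a=-3,\qquad b\ge-1,\qquad J=\tfrac12+\tfrac14(t+4).
\]
Now $\int_{-3}^{-1}hJ=F/2>0$ and $hJ\ge0$ on $[-1,2]$. So \eqref{balance} forces $b>2$.

The line $X_k(\cdot,0)$ crosses $\{t=2\}$ at a point $x_k'\to(2,0)$, whose second
coordinate is a lower contact point for $s=2$ by Lemma \ref{allcontact}. Let
$\nu_k',X_k',q_k'$ be the associated objects. By Lemma \ref{barrier} and \eqref{m},
$q_k'$ is bounded on compact subsets of $[2,3)\times\R$. Both $q_k$ and $q_k'$ are
bounded at $x_k'$, so \eqref{q} gives $|\nu_k-\nu_k'|\le C\ve_k$.

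It follows that $X_k(t,0)=X_k'(t+o(1),O(1))$. By \eqref{q} again, $\sqrt{q_k}$ and
$\sqrt{q_k'}$ differ by at most $C$ when evaluated at the same point of $\Omega$. Hence
$q_k(t,0)$ is bounded for each $t\in(2,3)$, and $b=3$. But then
\[
0=\int_{-3}^3hJ=-\frac14\int_{-3}^3H<0 .
\]
This contradiction rules out \eqref{hyp}.
\end{proof}

\section{A counterexample without the Dini condition}

Theorem \ref{main} fails for weaker moduli, already when $\ve=1$.

\begin{theorem}\label{nondini}
Let $\omega$ be a concave modulus that is not Dini. Let $\Omega=\Omega^*=B_1$, $g=1$
and $\ve=1$. There are smooth densities $f$ with modulus $\omega$ and
$\frac12\le f\le2$, whose optimal mappings $T$ are smooth and for which the largest
eigenvalue of $DT(0)$ is arbitrarily large.
\end{theorem}

We adapt the familiar device of a quadratic polynomial that degenerates slowly from
scale to scale. For the standard Monge--Amp\`ere equation, compare \cite{W}.

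\begin{proof}
We may assume that $\omega(1)\le1$. For small $\alpha,r_0>0$ put
\[
r_k=4^{-k}r_0,\qquad\rho_k=8^{-k}r_0,\qquad\alpha_k=\alpha\,\omega(\rho_k),\qquad
s_k=\sum_{j<k}\alpha_j\le\alpha k .
\]
Since $\omega$ is not Dini, $s_k\to\infty$. We require $e^{(2n+3)\alpha}\le2$. Let
\[
P_k=\diag(e^{s_k},e^{-s_k},1,\dots,1),\qquad Q_k=\tfrac12|P_kx|^2,\qquad
E_k=\{|P_kx|<r_k\}.
\]
Then $E_{k+1}\subset\frac12E_k$. With $\chi$ as in Section 4, set
\[
v=Q_0+\sum_{k<N}\chi(|P_kx|/r_k)\,(Q_{k+1}-Q_k),\qquad u=v-Q_0 .
\]
On $E_N$ we have $v=Q_N$. On $E_k\setminus E_{k+1}$, $k<N$, we have
$v=r_k^2\Psi_k(P_kx/r_k)$, where $\|\Psi_k-Q_0\|_{C^3(B_1)}\le C\alpha_k$.

Since $\det P_k=1$, it follows that $\det D^2v=1+\sum_{k<N}\varphi_k$, where
$\varphi_k$ is smooth and vanishes outside $E_k\setminus\frac12E_k$, with
$|\varphi_k|\le C\alpha_k$ and $|D\varphi_k|\le C\alpha_k/\rho_k$. By concavity,
\[
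|\varphi_k(x)-\varphi_k(x')|\le C\alpha\,\omega(\rho_k)\min\{1,|x-x'|/\rho_k\}
\le C\alpha\,\omega(|x-x'|).
\]
At most one $\varphi_k$ is nonzero at any point. So $\det D^2v$ has modulus
$C\alpha\omega$ and differs from $1$ by at most $C\alpha$.

Write $b=e^{\alpha k}$. On $E_k\setminus E_{k+1}$ for $k<N$, and on $E_N$ for $k=N$,
\[
|Du|\le Cbr_k\le Cr_0,\qquad|D^2u|\le Cb^2,\qquad|D^3u|\le Cb^3/r_k .
\]
The mapping $T=x+Du/\sqrt{1-|Du|^2}$ differs from $Dv$ by a smooth function of $Du$
that vanishes to third order at $0$. Hence $|DT-D^2v|\le Cb^4r_k^2$ and
$|D(DT-D^2v)|\le Cb^5r_k$. This gives
\[
|D(\det DT-\det D^2v)|\le Cb^{2n+3}r_k\le Cr_0 ,
\]
and the difference of the determinants vanishes outside $B_{r_0}$. By concavity,
$\omega(s)\ge\omega(2)s/2$ on $[0,2]$. We can therefore fix $\alpha$ and $r_0$,
independently of $N$, so that $f=\det DT$ has modulus $\omega$ on $B_1$ and
$\frac12\le f\le2$.

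The map $T$ is a local diffeomorphism of $\R^n$ equal to the identity outside
$B_{r_0}$. So it is a global diffeomorphism, it preserves $B_1$, and $T_\#f=g$. For each
$y$, the function $u+c_1(\cdot-y)$ tends to infinity at infinity and has $T^{-1}(y)$ as
its only critical point. Thus \eqref{cconv} holds and $T$ is optimal. Finally,
$DT(0)=P_N^2$ has the eigenvalue $e^{2s_N}$, which tends to infinity with $N$.
\end{proof}

\section{Remarks and perspectives}

The jump of $T_0$ in Section 4 is tangent to the hyperplane that carries it. Such a
shear does not contribute to the divergence. This explains how Theorems \ref{main} and
\ref{jump} can hold together, and it shows that the eigenvalue bound alone cannot
yield the continuity hoped for in \cite[Section 5]{LSW}.

In our example $f-g$ has the signs $+,-,+,-$ along the long rays, which the convexity
hypothesis of \cite{LSW2} excludes. By Theorem \ref{jump}, that hypothesis cannot be
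replaced by smoothness or smallness of $f-g$. The example also uses an open gap where
$f=g$, so it leaves open whether $T_0$ is continuous for real analytic densities. We do
not know whether $T_0$ and $\sigma$ always have locally bounded variation for smooth
positive densities. Finally, we have neither used nor proved the convergence
$T_\ve\to T_0$.

\end{document}
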